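\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\title{Envy-Free Cake-Cutting for Many Agents:\\ Brute Force Is Optimal, Even with Extra Cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For up to five agents with monotone valuations, a connected $\eps$-envy-free division of a cake can be found with $\polylog(1/\eps)$ queries, while seven agents are known to need $\Omega(\eps^{-1/3})$. For any fixed number of agents, one can ask for the value of every interval with endpoints on a grid, which takes $O(\eps^{-2})$ queries. We prove that this brute-force algorithm is optimal: for every sufficiently large constant number $n$ of agents, the deterministic query complexity is $\Theta(\eps^{-2})$. Up to logarithmic factors, the same bound holds for randomized communication.

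The difficulty is not caused by insisting on exactly $n-1$ cuts. For an absolute constant $c>0$, both lower bounds hold even if $(1+c)n$ cuts are allowed and $cn$ agents may be arbitrarily envious. Under the same relaxations we obtain the optimal exponent, one, for additive valuations. In particular, every bounded envy-free protocol must sometimes make linearly many more cuts than an envy-free division requires.
\end{abstract}

{\small\paragraph{AI usage disclosure.} The results and the text of this paper were produced by an AI system. The proofs have not been independently checked.}

\section{Introduction}

In cake cutting, $n$ agents with different preferences share the interval $[0,1]$. An allocation $(A_1,\dots,A_n)$ is \emph{$\eps$-envy-free} if $v_i(A_i)\ge v_i(A_j)-\eps$ for all agents $i,j$. By classical theorems~\cite{Str80,Woo80,Su99}, zero envy can be achieved with $n-1$ cuts, so that every agent receives an interval. The proofs are topological and do not say how much must be learned about the agents in order to find the cuts.

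We study this question for the monotone Lipschitz valuations of Hollender and Rubinstein~\cite{HR25}, with $n$ fixed. Polylogarithmically many value queries in $1/\eps$ suffice for three agents~\cite{DQS12} and for four~\cite{HR25}. Filos-Ratsikas, Hollender, Latifian and Tyrovolas~\cite{FHLT26}, and independently Mackenzie and Suzuki~\cite{MS26}, recently extended this to five agents. Mackenzie and Suzuki also proved that seven or more agents need $\Omega(\eps^{-1/3})$ queries, even with additive valuations.

For larger populations this leaves two basic questions. The first is whether anything beats brute force. An algorithm can learn the value of every interval to within $\eps$ using $O(\eps^{-2})$ queries. Additive instances can be solved with $O(\eps^{-1})$ queries~\cite{BN22}, so they cannot show that this is necessary. The second question is whether a few extra cuts help. With no limit on the number of cuts, additive instances can be solved exactly with a number of queries that depends only on $n$~\cite{AM16,Aziz26}. One might hope that the hardness disappears as soon as the algorithm has some spare degrees of freedom.

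\paragraph{Our contribution.}
We answer both questions negatively. An \emph{$(\eps,c)$-solution} is an allocation of the whole cake that has at most $(1+c)n$ cuts and in which at least $(1-c)n$ agents envy nobody by more than $\eps$. Every connected $\eps$-envy-free allocation is an $(\eps,c)$-solution.

\begin{theorem}\label{thm:main}
There are absolute constants $n_0$ and $c>0$ such that, for every fixed $n\ge n_0$, finding an $(\eps,c)$-solution requires:
\begin{enumerate}
\item[(a)] for monotone valuations, $\Omega(\eps^{-2})$ value queries by a deterministic algorithm;
\item[(b)] for monotone valuations, $\eps^{-2}/\polylog(1/\eps)$ bits of randomized communication, and as many value queries by a randomized algorithm;
\item[(c)] for additive valuations, $\eps^{-1}/\polylog(1/\eps)$ bits of randomized communication, and as many Robertson--Webb queries by a randomized algorithm.
\end{enumerate}
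\end{theorem}

Brute force finds a connected $\eps$-envy-free allocation and matches (a) up to a constant factor, and (b) and (c) up to logarithmic factors. Hence the problem studied in~\cite{HR25,FHLT26} has deterministic query complexity $\Theta(\eps^{-2})$ for all but finitely many $n$. Monotone valuations are then quadratically harder than additive ones. Part (c) implies that, for $n\ge n_0$, an exact envy-free protocol whose number of queries is bounded in terms of $n$ must make more than $(1+c)n$ cuts on some instance.

The constant $n_0$ is very large and $c$ is very small, and we do not estimate them. Our proof says nothing about small populations such as six or seven agents.

\subsection{Technical Overview}

\paragraph{A problem with no small separator.}
A valuation is essentially a table with $K\times K$ entries, where $K\approx1/\eps$. We need a search problem that forces us to read a constant fraction of such a table. We use the following one: given a flow with a known source, find a vertex where conservation fails. On the planar grid, $O(K)$ probes suffice, because one can measure the flow across a line and recurse. On an expander with $K^2$ vertices, $\Omega(K^2)$ probes are needed. The Margulis expander lives on the $K\times K$ grid and its edges are given by affine maps. This makes it compatible with Lipschitz valuations.

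\paragraph{From flows to circuits.}
We draw the flow in five dimensions and surround it by a vector field that vanishes only where conservation fails. The field at a point depends on a bounded number of table entries. It can therefore be approximated by a circuit with a \emph{constant} number of gates, each a Lipschitz function of two variables.

\paragraph{From circuits to cakes.}
A piece $[a,b]$ has a price $p(a,b)$. A cycle of agents, each attracted to two pieces, forces the prices of a row of pieces to agree, up to bonuses that depend on distant cuts. The equation for one piece determines its right endpoint from its left endpoint and its bonus. The row thus behaves like a program with one register, and it can evaluate the circuit.

\paragraph{Extra cuts.}
We place $\Omega(n)$ such rows on the cake, and keep all valuations close to length. With few extra cuts, some row is undisturbed. However, the algorithm can shift this row and change its common price, by amounts much larger than the numbers in the program. We make the program periodic, so that these two parameters lie on a torus. Each row then contains finitely many copies of the program, arranged so that at least one runs correctly at every point of the torus.

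\subsection{Related work}

\paragraph{Lower bounds for cake cutting.}
Stromquist~\cite{Str08} ruled out finite protocols for exact connected division. Br\^anzei and Nisan~\cite{BN22,BN19} studied the query and communication complexity of approximate division. Hollender and Rubinstein~\cite{HR25} proved a polynomial communication lower bound for four non-monotone agents. The closest result to ours is the bound of Mackenzie and Suzuki~\cite{MS26}, which concerns connected allocations and needs far fewer agents. Gao et al.~\cite{GRRS24} proved hardness under strong relaxations of fairness, for preferences that may depend on the entire division.

\paragraph{Encoding equations by envy.}
Kawase, Roy and Sanpui~\cite{KRS26} proved PPAD-completeness for additive valuations and a growing number of agents. The cycle of agents with two preferred pieces each, and the summation of their envy inequalities, are their idea. It was developed further in~\cite{MS26}. We add prices that are general functions of both endpoints, and the mechanism that withstands extra cuts.

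\paragraph{Fixed points and communication.}
Our vector field follows Hirsch, Papadimitriou and Vavasis~\cite{HPV89}. Drawing an arc by updating two copies of a vertex in turn is as in Rubinstein~\cite{Rub16}, and our circuits are a variant of generalized circuits~\cite{CDT09}. The adversary in Lemma~\ref{lem:det} is in the style of lower bounds for Tseitin formulas on expanders~\cite{Urq87}. Lemma~\ref{lem:comm} adapts the End-of-Line lower bound of G\"o\"os and Rubinstein~\cite{GR18}, including their two ways of breaking a link, and the randomized reductions of~\cite{RW92,GP18}. We prove it in full because we need a graph with a particular geometry.

\section{Preliminaries}

Write $[n]=\{1,\dots,n\}$ and $\clip(x)=\max(-1,\min(1,x))$. A \emph{piece} is a finite union of intervals, taken up to finitely many points, and $\lambda$ denotes length. A \emph{valuation} assigns a number to each piece, and satisfies $v(\emptyset)=0$, $v(S)\le v(T)$ for $S\subseteq T$, and $|v(S)-v(T)|\le\lambda(S\triangle T)$. Its restriction to intervals is a monotone $1$-Lipschitz valuation in the sense of~\cite{HR25,FHLT26}, so our lower bounds apply to their model. A valuation is \emph{additive} if it has a density. An \emph{allocation} is a partition of the cake into $n$ pieces, and its \emph{cuts} are the points at which the owner changes. Throughout, $\eps$ is sufficiently small in terms of $n$.

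\paragraph{Queries and communication.}
A \emph{value query} returns $v_i(S)$ for any piece $S$. A \emph{Robertson--Webb query} either evaluates an interval, or specifies $a$ and a value and returns the leftmost $b$ for which $[a,b]$ has that value. In a \emph{communication protocol}, each agent knows her own valuation, messages and random bits are public, and the transcript determines the output. Randomized algorithms and protocols must succeed with probability at least $2/3$ on every instance.

\paragraph{Brute force.}
Rounding the cuts of a connected envy-free allocation to a grid of mesh at most $\eps/4$ gives an $\eps$-envy-free allocation. So it suffices to query all $O(\eps^{-2})$ grid intervals for each agent, or the $O(\eps^{-1})$ grid prefixes in the additive case. Announcing rounded answers costs $O(\log(1/\eps))$ bits each.

\begin{definition}
A \emph{circuit} of size $t$ has gates $(g_k,i_k,j_k)$ for $k\in[t]$. Here $i_k,j_k\in[t]$, the function $g_k\colon\RR^2\to\RR$ is $1$-Lipschitz in each argument, and $|g_k(0,0)|\le1$. Cycles are allowed. A \emph{$\delta$-solution} is a vector $y\in\RR^t$ with
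\[
|y_k-g_k(\clip y_{i_k},\clip y_{j_k})|\le\delta\qquad\text{for all }k.
\]
The circuit is \emph{unary} if each $g_k$ is affine or depends only on its first argument.
\end{definition}

For a gate function $g$, let $p_g(a,b)$ be the unique $w$ satisfying
\begin{equation}\label{eq:pg}
b=2a+2w+g(a,w).
\end{equation}
The right-hand side has slopes in $[1,3]$ in both variables. Hence $p_g$ has slopes in $[1/3,1]$ in $b$ and in $[-3,-1/3]$ in $a$, and $|p_g(0,0)|\le1$.

\begin{definition}
Let $d\in\{1,2\}$. Consider a digraph without loops or parallel arcs, on a vertex set $V\subseteq\{-K,\dots,K\}^d$ that contains $0$. It is \emph{$(D,B)$-smooth} if there are $B$-Lipschitz maps $\sigma_1,\dots,\sigma_D\colon\ZZ^d\to\ZZ^d$ such that every in-neighbour and out-neighbour of a vertex $u$ is among the points $\sigma_r(u)$. A \emph{flow} $f$ assigns a value in $\{0,\dots,D\}$ to each arc. A vertex $u$ is \emph{balanced} if its outflow minus its inflow equals $1$ for $u=0$, and equals $0$ for $u\ne0$.
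\end{definition}

Every flow has an unbalanced vertex, since the net outflows sum to zero. A \emph{probe} reveals the flow on all arcs at one vertex. In a \emph{shared flow}, Alice and Bob hold vectors $a_e,b_e\in\mathbb{F}_2^4$ for each arc $e$, and $f(e)=\langle a_e,b_e\rangle\in\{0,1\}$.

\section{Simulating a Circuit on the Cake}

In this section the indices $i_k,j_k$ are public, while the gate functions may be unknown.

\begin{theorem}\label{thm:sim}
For every $t$ there are $n_0$ and $c>0$ such that the following holds for each fixed $n\ge n_0$. Every circuit of size $t$ can be turned into valuations for $n$ agents so that an $O(\eps)$-solution of the circuit can be read from any $(\eps,c)$-solution, without knowing the gate functions. Each $v_i$ depends on at most one gate function $g$, and $v_i(S)$ is determined by the value of $p_g$ at one point, which depends only on $i$ and $S$.

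For a unary circuit, the valuations can instead be taken additive. Then $v_i([0,x])$ is determined by the values of $g$ at $O(1)$ points. Each of these points is a fixed piecewise linear function of $x$.
\end{theorem}

We pass through an intermediate system of equations.

\begin{definition}
A \emph{system} of length $m$ and amplitude $H$ consists of the following.
\begin{itemize}
\item Each position $j\in[m]$ has a \emph{price} $p_j\colon\RR^2\to\RR$. It is non-increasing in its first argument, non-decreasing in its second, $3$-Lipschitz in each, and satisfies $|p_j(a,b)-(b-a)|\le H$. The position is \emph{plain} if $p_j(a,b)=b-a$.
\item There is a linear order $\prec$ on $[m]$.
\item There are disjoint pairs $\{e,e+1\}$ of plain positions with $e\prec e+1$, called \emph{links}. Each has a $1$-Lipschitz function $\psi_e\colon\RR\to[-H,H]$.
\end{itemize}
For $x=(x_0,\dots,x_m)$, the \emph{net price} of position $j$ is
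\[
E_j(x)=p_j(x_{j-1},x_j)-\sum_{\text{links with }e\prec j\prec e+1}\psi_e(x_e).
\]
We call $x$ \emph{$\delta$-level} if all net prices are within $\delta$ of each other. The system is \emph{separable} if every price has the form $\Phi(b)-\Psi(a)$ and no two positions that are cyclically consecutive in $\prec$ differ by one.
\end{definition}

\begin{lemma}\label{lem:cake}
Consider a system of length $m\ge10$ and amplitude $H$. Let $n\ge20m$ and $c=1/(400m)$. There are valuations for $n$ agents such that an $O_{n,H}(\eps)$-level vector can be read from the cuts of any $(\eps,c)$-solution. They can be taken additive if the system is separable.
\end{lemma}

\begin{proof}
We define $4$-Lipschitz valuations on the cake $[0,n]$. Shrinking the cake and dividing values by $4n$ restores the normalization, so the envy tolerance on $[0,n]$ is $\delta=4n\eps$. Put
\[
\beta=\frac1{400m},\qquad\kappa=\frac{\beta}{10m},\qquad\gamma=\frac{\kappa}{5n},
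\]
and assume $\delta\le\kappa$. Replacing $p_j(a,b)$ by $\zeta p_j(a/\zeta,b/\zeta)$ and $\psi_e(x)$ by $\zeta\psi_e(x/\zeta)$ only rescales the system. We may thus assume that its amplitude is $\gamma/2$.

Let $q_j^+=q_j^-=p_j$, except that for each link we set
\[
q_e^+(a,b)=b-a+\psi_e(b),\qquad q_{e+1}^-(a,b)=b-a+\psi_e(a).
\]
These functions have the monotonicity and Lipschitz properties of prices, and are within $\gamma$ of $b-a$. Let $j'$ denote the cyclic successor of $j$ in $\prec$. Both $q_j^+(x_{j-1},x_j)-E_j$ and $q_{j'}^-(x_{j'-1},x_{j'})-E_{j'}$ equal the sum of $\psi_e(x_e)$ over the links with $e\preceq j\prec e+1$. Therefore
\begin{equation}\label{eq:tele}
q_{j'}^-(x_{j'-1},x_{j'})-q_j^+(x_{j-1},x_j)=E_{j'}(x)-E_j(x).
\end{equation}

\emph{The valuations.}
Choose $\lfloor n/(3m)\rfloor$ disjoint \emph{zones} $[u,u+3m]$. Each zone has two \emph{rows}, with origins $u+2$ and $u+m+7/2$. A row with origin $o$ has centres $z_j=o+j-1/2$ and \emph{cores} $C_j=[z_j-0.1,z_j+0.1]$ for $j\in[m]$. It has $m$ agents of its own, one for each pair $(j,j')$. This agent has two \emph{slots}, $(z_j,C_j,q_j^+)$ and $(z_{j'},C_{j'},q_{j'}^-)$. Agents belonging to no row have valuation $\lambda$.

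For a slot $(z,C,q)$ and a piece $S$, put $a=z-\lambda(S\cap[z-1,z])$ and $b=z+\lambda(S\cap[z,z+1])$, and consider
\begin{equation}\label{eq:slot}
\beta+q(a,b)-\lambda(C\setminus S).
\end{equation}
The agent's value $v(S)$ is the maximum of $\lambda(S)$ and the two quantities \eqref{eq:slot}. This is monotone and $4$-Lipschitz, and $v(\emptyset)=0$.

For a separable system we can use a density instead. Write $q(a,b)=\Phi(b)-\Psi(a)$. For each of the two slots, use density $\Psi'$ on $[z-1,z]$ and $\Phi'$ on $[z,z+1]$, and add mass $\beta+q(z,z)$ uniformly on $C$. Use density $1$ elsewhere. The two slots do not overlap, by separability. The integral of $\Phi'$ or $\Psi'$ over an interval is within $2\gamma$ of its length.

In both cases, for every piece $S$ with at most $2n$ intervals:
\begin{enumerate}
\item[(V1)] $\lambda(S)-\kappa\le v(S)\le\lambda(S)+3\beta$;
\item[(V2)] $v(S)\le\lambda(S)+\kappa$ if $S$ avoids both cores of the agent;
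\item[(V3)] $v(S)=\beta+q(a,b)$ if $C\subseteq S=[a,b]\subseteq[z-1,z+1]$ for one of her slots, and $S$ avoids her other core.
\end{enumerate}

\emph{Some row is undisturbed.}
Fix an $(\eps,c)$-solution, and call an agent \emph{content} if her envy is at most $\delta$. Let $\ell\ge1$ be the largest length of a piece. By (V1), the piece of a content agent has length at least $\ell-4\beta$. So $(1-c)(\ell-4\beta)\le1$, and these lengths are all within $6\beta$ of $1$.

The cuts form at most $(1+c)n+1$ intervals. Call one \emph{good} if it is the whole piece of a content agent. Every other content agent owns at least two intervals. Hence at least $(1-3c)n-1$ intervals are good, and at most $4cn+2$ are not. Discard each zone that meets an interval that is not good, or that has an agent who is not content. This discards at most $9cn+4<\frac12\lfloor n/(3m)\rfloor$ zones when $n\ge40m$, and fewer than all zones when $n\ge20m$.

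In a remaining zone, all cuts are within $3m\cdot6\beta<0.05$ of consecutive terms of a progression with difference $1$. One of the two origins is within $1/4$ of this progression. For that row there are cuts $x_0,\dots,x_m$ with $|x_j-o-j|\le0.3$, such that each $I_j=[x_{j-1},x_j]$ is good. In particular $C_j\subseteq I_j\subseteq[z_j-1,z_j+1]$, and $I_j$ meets no other core of any row.

\emph{Its cuts are level.}
We claim that each $I_j$ is owned by one of the two agents with core $C_j$. Suppose not. By (V1) and (V2) for its owner, $\lambda(I_j)\ge\ell-3\kappa$. More generally, suppose that $\lambda(I_k)\ge\ell-3r\kappa$ with $r\le m$, and that agent $(k,k')$ does not own $I_k$. By (V3), her own piece is worth at least $\ell+\beta-(3r+2)\kappa>\ell+\kappa$ to her. By (V2) she owns $I_{k'}$, and by (V3) we get $\lambda(I_{k'})\ge\ell-3(r+1)\kappa$. The next agent in the cycle does not own $I_{k'}$, so the argument repeats. After $m$ steps it shows that $I_j$ is owned by the agent preceding it, a contradiction.

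A cycle has two perfect matchings. So either every agent $(j,j')$ owns $I_j$, or every such agent owns $I_{j'}$. By (V3) and \eqref{eq:tele}, either $E_{j'}\le E_j+\delta$ for all $j$, or $E_j\le E_{j'}+\delta$ for all $j$. In both cases $x$ is $m\delta$-level.
\end{proof}

Selecting the row in this proof uses the set of content agents. We regard a set of $(1-c)n$ content agents as part of the output. This loses no generality: it can be found with $O(n^2)$ further queries, or announced with $n$ bits.

\begin{lemma}\label{lem:system}
Every circuit of size $t$ can be turned into a system, whose length and amplitude depend only on $t$, such that for small $\delta$ an $O_t(\delta)$-solution of the circuit can be read from any $\delta$-level vector. The system is separable if the circuit is unary.
\end{lemma}

\begin{proof}
Put $m_0=12t+2$ and $P=2000m_0$. All link functions will be $P$-periodic, and so will all functions $p_j(a,b)-(b-a)$, in each argument. Write $x\approx y$ if $x-y$ is within $O_t(\delta)$ of $P\ZZ$. We refer to $x_{j-1}$ and $x_j$ as the cuts before and after position $j$. Let $\theta$ be the $P$-periodic function that is the identity on $[-12,12]$ and linear on $[12,P-12]$.

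\emph{Instructions.}
A gate $(g,i,j)$ is represented by four consecutive positions, called instructions.
\begin{center}
\begin{tabular}{clll}
& $p(a,b)$ & intended input $w$ & solution of $p(a,b)=w$\\ \hline
1 & $b$ & $\clip y_i$ & $b=w$\\
2 & $p_g(a,b)$ & $\clip y_j$ & $b=2a+2w+g(a,w)$\\
3 & $(b-a)/2$ & $-\clip y_i$ & $b=a+2w$\\
4 & $(b-a)/2$ & $-\clip y_j$ & $b=a+2w$
\end{tabular}
\end{center}
Applied in order, they output $g(\clip y_i,\clip y_j)$. For arbitrary inputs in $[-1,1]$, all four outputs lie in $[-11,11]$.

The actual price of an instruction is $b-a+h(\theta(a),\theta(b))$, where $h(a,b)=p(a,b)-(b-a)$. It agrees with $p$ on $[-12,12]^2$, where $|h|\le73$. The slopes of $h$ lie in $[-2,1]$ in $a$ and in $[-2/3,0]$ in $b$, and the negative slope of $\theta$ is smaller than $1/2$ in absolute value. So this is a valid price, and its slope in $b$ is everywhere at least $1/3$.

\emph{Processors.}
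A processor has $m_0$ positions. It begins with a link with $\psi=-\theta/2$. Then, for each $k\in[t]$, come the four instructions of gate $k$, followed by one link for each instruction whose intended input is $\pm\clip y_k$. That link has $\psi=\pm\clip\circ\,\theta$, with the corresponding sign. In the order $\prec$, each instruction lies alone between the two ends of its link. These $4t$ triples lie one after another between the two ends of the initial link. No other link will enclose a position of a processor.

\begin{claim}\label{cl:proc}
Suppose that all net prices of a processor are within $\delta$ of $s$, where $|s|\le1/2$. Then its first and last cuts differ by at most $100m_0$. If its first cut is $\approx s$, then the cuts after the fourth instructions, reduced modulo $P$, form an $O_t(\delta)$-solution.
\end{claim}

\begin{proof}
Consecutive cuts differ by at most $|s|+73+6+1+\delta<100$, which gives the first statement. Now let the first cut be $\approx s$. The middle cut of the initial link is then $\approx2s$, so this link contributes $-s+O(\delta)$. This cancels $s$ in all later equations. Thus every later plain position copies its cut up to $O(\delta)$. The price of every instruction is $w+O(\delta)$, where $w\in[-1,1]$ is the contribution of its own link.

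Proceed from left to right. Since each price has slope at least $1/3$ in $b$, the cut after an instruction is $\approx$ the value in the last column of the table. In particular, all cuts stay within $12$ of $P\ZZ$. Let $y_k\in[-12,12]$ be the residue of the cut after gate $k$. The links that follow this gate have cuts $\approx y_k$. So every instruction receives its intended input up to $O_t(\delta)$, and every gate equation holds up to $O_t(\delta)$.
\end{proof}

\emph{Groups.}
We next remove the assumption on the first cut. Let $r_1,r_2$ be the continuous functions with $r_i(x+P)=r_i(x)+P$ defined as follows. The function $r_1$ is zero on $[-P/4,P/4]$ and linear on $[P/4,3P/4]$. The function $r_2$ is zero on $[P/6,5P/6]$ and linear on $[5P/6,7P/6]$. A group consists, from left to right, of:
\begin{enumerate}
\item a link with $\psi(x)=x-r_1(x)$, which is $1$-Lipschitz;
\item a position with price $b-r_1(a)$, followed by a processor;
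\item a plain position $U$;
\item a position with price $b-r_2(a)$, followed by a second processor.
\end{enumerate}
In the order $\prec$, the link comes first and encloses only $U$. The other two positions and the two processors follow as separate blocks.

Suppose that all net prices of a group are within $\delta$ of $s$, where $|s|\le1/2$. Let $a$ be the cut before item 2. If $a\in[-P/4,P/4]+P\ZZ$, the first processor starts at a cut $\approx s$. Otherwise $a\in[P/4,3P/4]+P\ZZ$. The middle cut of the link is within $1$ of $a$. By the first part of Claim~\ref{cl:proc}, the cut after $U$ is within $100m_0+3<P/12$ of $r_1(a)+\psi(a)=a$. So $r_2$ maps it into $P\ZZ$, and the second processor starts at a cut $\approx s$. In both cases Claim~\ref{cl:proc} gives a solution.

\emph{The system.}
Finally we remove the assumption on $s$. Concatenate $P$ groups, numbered $\sigma=0,\dots,P-1$, in both orders. In group $\sigma$, replace the price $p$ of position $j$ by $p(a-(j-1)\sigma,b-j\sigma)+\sigma$, and each $\psi_e(x)$ by $\psi_e(x-e\sigma)$. Plain positions remain plain.

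Let $x$ be $\delta$-level. Put $s=E_1(x)=x_1-x_0$, let $N$ be an integer nearest to $s$, and set $x_j'=x_j-jN$. Consider the group $\sigma=N\bmod P$. By periodicity, its net prices at $x$ exceed those of the unmodified group at $x'$ by exactly $N$. The latter are therefore within $\delta$ of $s-N\in[-1/2,1/2]$, and we obtain a solution as above.

For a unary circuit, \eqref{eq:pg} shows that all prices have the form $\Phi(b)-\Psi(a)$. To make the system separable, double its length $m$ by appending plain positions. Insert one of them after each old position in $\prec$, keeping $m+1$ away from $m$. This does not change the old net prices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sim}]
Combine Lemmas~\ref{lem:cake} and~\ref{lem:system}. Neither decoding step uses the gate functions. A gate function enters only through $p_g$, in second instructions, and the neighbours of an instruction in $\prec$ are plain. So each agent has at most one slot that depends on a gate function. The remaining statements follow from \eqref{eq:slot} and, in the additive case, by integrating the density.
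\end{proof}

\section{Encoding a Flow in a Circuit}

Fix a $(D,B)$-smooth digraph, with $K\ge2$ and $B\ge1$. By truncation, we may assume that the maps $\sigma_r$ take values in $[-K,K]^d$. The \emph{tables} of a flow are the functions $u\mapsto f(u,\sigma_r(u))$ and $u\mapsto f(\sigma_r(u),u)$ on $\ZZ^d$, with value $0$ where there is no arc. For a shared flow, each is replaced by eight tables, holding the bits of $a_e$ and $b_e$. Let $\widehat T$ denote the multilinear interpolation of a table $T$. Constants in this section depend only on $D$.

\begin{theorem}\label{thm:flow}
There is a constant $C$ such that every flow can be turned into a circuit of constant size, unary if $d=1$, with the following property. For $\delta\le1/(CKB^C)$, an unbalanced vertex can be read from any $\delta$-solution without knowing the flow. The only gate functions that depend on the flow have the form
\begin{equation}\label{eq:table}
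\widehat T(\alpha a,\alpha'w)/\alpha''\quad(d=2),\qquad\widehat T(\alpha a)/\alpha''\quad(d=1),
\end{equation}
for a table $T$ and public numbers $0<\alpha,\alpha'\le\alpha''\le CKB^C$.
\end{theorem}

\paragraph{Drawing the flow.}
Write points of $\ZZ^5$ as $(p,q,\dots)$ with $p,q\in\ZZ^d$. For each arc $(u,w)$, send $f(u,w)$ units from $(u,u,0)$ to $(u,w,0)$ and then to $(w,w,0)$, changing the coordinates one after another in increasing order of index. Also send one unit down the positive fifth axis into the origin.

The net outflow is nonzero exactly at the points $(u,u,0)$ with $u$ unbalanced. We call the closed unit cubes centred at these points \emph{bad}, and the cubes centred at other lattice points \emph{good}. A lattice edge along which $q$ changes is used only by arcs out of $p$. An edge along which $p$ changes is used only by arcs into $q$. Hence each lattice edge has net flow at most $D^2$ in absolute value.

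\paragraph{The vector field.}
If a lattice edge in the hyperplane $z_5=0$ carries net flow $k$, mark $|k|$ \emph{ports} in the interior of the cube facet that it crosses. The ports lie in the hyperplane, in positions that depend only on $k$ and the direction of the edge. The edges on the fifth axis have one port, at the centre of the facet.

In each good cube, join incoming to outgoing ports by disjoint smooth curves that are straight and perpendicular to the facets near their ends. Above the origin cube, follow the fifth axis. In the origin cube, let this curve descend monotonically into the hyperplane. Keep all other curves in the hyperplane, which has dimension four and so leaves room to make them disjoint. There are finitely many patterns of ports, and we fix one choice for each. For a small constant $\rho$, the tubes of radius $3\rho$ around the curves are embedded and disjoint. They meet the boundary of their cube only in discs around the ports.

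Outside the tubes, let $F_0=e_5$. For a point in a tube, let $\tau$ be the unit tangent at the nearest point of the curve, and $\nu$ the unit vector towards that point. Let $F_0$ equal $\tau,\nu,-\tau,e_5$ at distances $0,\rho,2\rho,3\rho$, and interpolate linearly in the distance. Since $\nu\perp\tau$ and $\tau\ne e_5$, this field does not vanish. On a facet it depends only on the flow across that facet. The same rule therefore defines $F_0$ on the boundary of each bad cube, and we extend it continuously inside, in a fixed way for each pattern. Finally, put
\[
F(z)=F_0(z)-\clip(\max(0,z_5-1))\cdot(\clip z_1,\dots,\clip z_4,0).
\]

Let $K'=K+1$ and $\Omega=[-K',K']^5$. For $z\in\Omega$, let $\mathcal N(z)$ be the cone of vectors $v$ such that $v_i>0$ only if $z_i=K'$, and $v_i<0$ only if $z_i=-K'$.

\begin{lemma}\label{lem:field}
There is a constant $\eta>0$ such that $F(z)$ has distance more than $\eta$ from $\mathcal N(z)$ whenever $z\in\Omega$ lies in a good cube.
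\end{lemma}

\begin{proof}
We first show that $F(z)\notin\mathcal N(z)$. Suppose that $z_5\le1$. In the interior of $\Omega$ we have $F(z)=F_0(z)\ne0$, and on the boundary we have $F(z)=e_5\notin\mathcal N(z)$. Suppose next that $z_5>1$. If $z_i\ne0$ for some $i\le4$, then $F_i(z)z_i<0$, because both $\nu$ and the added term point towards the fifth axis. Otherwise $F(z)=-e_5$, so $F_5(z)z_5<0$. In both cases $F(z)\notin\mathcal N(z)$.

The distance from $F(z)$ to $\mathcal N(z)$ is lower semicontinuous, so it has a positive minimum on each good cube. Up to translation, the restrictions of $F$ and $\Omega$ to a cube come from a finite list that depends only on $D$.
\end{proof}

We define the \emph{features} of $\xi\in\ZZ^5$ as follows. Consider all lattice points $\xi'=(p,q,\dots)$ with $\|\xi'-\xi\|_\infty\le2$. Take all table entries at these $p$ and $q$. Also take the signs of all differences between numbers in the list consisting of $0$ and the coordinates of all these $\xi'$, $\sigma_r(p)$ and $\sigma_r(q)$. This gives $O(1)$ bounded integers.

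\begin{lemma}\label{lem:local}
There is a continuous function $\Gamma$, depending only on $D$, such that
\[
F(z)=\Gamma(\mathrm{features}(\xi),\,z-\xi)\qquad\text{whenever }\xi\in\ZZ^5\text{ and }\|z-\xi\|_\infty\le1.
\]
\end{lemma}

\begin{proof}
Whether a lattice edge lies on the route of an arc $(p,\sigma_r(p))$ or $(\sigma_r(q),q)$, and in which direction, is decided by comparing coordinates. So is the question of whether two indices $r$ give the same arc. The features therefore determine the port patterns of all cubes adjacent to the cube of $\xi$, and of that cube itself. They also determine the added term as a function of $z-\xi$. This defines $\Gamma$ on finitely many copies of $[-1,1]^5$, and we extend it continuously.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
We first approximate $F$ by an acyclic computation. For $\pi\in\{0,1\}$, let $R_\pi\colon\RR\to\RR$ equal $k$ on $[k-3/4,k+3/4]$ for each integer $k\equiv\pi\pmod2$, and be linear in between. Choose Lipschitz functions $\omega_0,\omega_1\ge0$ with sum $1$, such that $\omega_\pi$ is supported on these flat parts of $R_\pi$.

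For each $\pi\in\{0,1\}^5$, compute $\xi^\pi=(R_{\pi_i}(z_i))_{i\le5}$ and its features. Here we use multilinear interpolation for the tables and the maps $\sigma_r$, and $\clip$ in place of the sign. The results are always bounded. They are the true features of a lattice point within distance $3/4$ of $z$ whenever $\prod_i\omega_{\pi_i}(z_i)\ne0$. By Lemma~\ref{lem:local},
\[
F(z)=\sum_{\pi\in\{0,1\}^5}\ \prod_{i\le5}\omega_{\pi_i}(z_i)\cdot\Gamma(\mathrm{features}(\xi^\pi),\,z-\xi^\pi).
\]
The right-hand side is a fixed continuous function of $O(1)$ bounded numbers: the weights, the features and the offsets. By the Weierstrass theorem, we can replace it by a fixed polynomial, obtaining $\widetilde F$ with $\|\widetilde F-F\|\le\eta/2$. A polynomial of bounded numbers can be computed by affine operations and truncated squaring.

Thus $\widetilde F$ is computed from $z$ in $O(1)$ steps. Each step is an affine function of two variables, or a Lipschitz function of at most $d$ variables. Choose $\Lambda=O(B)$ that bounds all their Lipschitz constants. Take it large enough that $K'\Lambda$ bounds all values computed for $z\in\Omega$, and the value of each step at zero. Represent $z_i$ as $K'\clip y_i$ for $i\le5$, and store the result of step $k$ divided by $K'\Lambda^k$. Every step now becomes a valid gate, and table look-ups take the form \eqref{eq:table}.

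To close the circuit, let gate $i\le5$ add $\clip y_i$ to the output of the step $k(i)$ that computes $\widetilde F_i$. By induction over the steps, a $\delta$-solution satisfies
\[
K'\Lambda^{k(i)}(y_i-\clip y_i)=\widetilde F_i(z)+O(\delta K'\Lambda^{k(i)})\qquad(i\le5).
\]
The left-hand sides form a vector in $\mathcal N(z)$. For a suitable $C$, it follows that $F(z)$ is within $\eta$ of $\mathcal N(z)$. By Lemma~\ref{lem:field}, every cube containing $z$ is bad. Rounding $z$ gives an unbalanced vertex.
\end{proof}

\section{The Lower Bounds}

It remains to find smooth digraphs on which unbalanced vertices are hard to locate.

\begin{lemma}\label{lem:det}
For $d=2$ and every $K$, there is an $(O(1),O(1))$-smooth digraph on which every deterministic algorithm needs $\Omega(K^2)$ probes to find an unbalanced vertex.
\end{lemma}

\begin{proof}
The Margulis graph on $(\ZZ/K\ZZ)^2$ joins $(x,y)$ to $(x\pm2y,y)$, $(x\pm(2y+1),y)$, $(x,y\pm2x)$ and $(x,y\pm(2x+1))$. All its nontrivial eigenvalues have absolute value at most $5\sqrt2$; see \cite{GG81} and \cite[Section~8]{HLW06}. Let $A$ be the $25$th power of its adjacency matrix. It has row sums $\Delta=8^{25}$ and nontrivial eigenvalues at most $\Delta/20$ in absolute value.

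Let $V=\{0,\dots,K-1\}^2$ and $N=K^2$. For distinct $u,w$ with $A_{uw}>0$, include the arc $(u,w)$, with capacity $A_{uw}$. The neighbours of $u$ are obtained by applying one of $O(1)$ fixed affine maps and subtracting one of $O(1)$ vectors in $K\ZZ^2$. So the digraph is $(O(1),O(1))$-smooth. Write $e(S,T)=\sum_{u\in S,w\in T}A_{uw}$. The eigenvalue bound gives
\begin{equation}\label{eq:mix}
e(S,S)\le\Delta|S|\left(\frac{|S|}{N}+\frac1{20}\right).
\end{equation}

The adversary maintains a set $R$, initially empty, and flow values within the capacities on all arcs touching $R$. All vertices of $R$ are balanced, and $e(u,R)\le\Delta/10$ for each $u\notin R$.

We claim that, for any $t\notin R$, these values extend to a flow whose only unbalanced vertex is $t$. This asks for a flow on $V\setminus R$ with prescribed net outflows that sum to zero. Let $S\subseteq V\setminus R$ be nonempty, with $|S|\le N/2$. Its prescribed net outflow is at most $0.1\Delta|S|+1$ in absolute value. By \eqref{eq:mix}, the capacity between $S$ and $V\setminus(R\cup S)$ is at least $0.35\Delta|S|$ in each direction. Larger sets are handled by taking complements in $V\setminus R$. The integral max-flow min-cut theorem proves the claim.

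When $u$ is probed, add it to $R$, and then repeatedly add any vertex $w$ with $e(w,R)>\Delta/10$. Choose $t$ outside the enlarged set, apply the claim to the old set, and keep the resulting values on all arcs touching the enlarged set.

This is possible for $Q=\lfloor N/40\rfloor$ probes, because $|R|$ stays below $2Q$. Indeed, otherwise let $S$ be the first $2Q$ vertices added. At least $Q$ of them were added by the second rule, so $e(S,S)>2Q\Delta/10$, contradicting \eqref{eq:mix}. If an algorithm makes fewer than $Q$ probes, treat its output as one more probe. The output is then balanced in a flow consistent with all answers.
\end{proof}

For communication we use \emph{unique disjointness}. Alice and Bob hold $x,y\in\{0,1\}^N$ with $\sum_ix_iy_i\le1$, and must decide whether this sum is zero. This needs $\Omega(N)$ bits of randomized communication~\cite{KS92,Raz92}.

\begin{lemma}\label{lem:comm}
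Let $d\in\{1,2\}$. For every large $k$ there is an $(O(1),O(k^4))$-smooth digraph with $K=O(k^42^k)$ on which finding an unbalanced vertex of a shared flow needs $\Omega(2^{dk})$ bits of randomized communication.
\end{lemma}

\begin{proof}
\emph{The digraph.}
Put $M=2^k$, $N=M^d$ and $L=5k^2$. Start with the de Bruijn graph, which has \emph{nodes} $u\in\{0,\dots,M-1\}^d$ and edges $u\to2u+b\bmod M$ for $b\in\{0,1\}^d$. Replace each node by $L$ \emph{lanes}. A lane is a directed path consisting of $2^dL$ entrances, a centre, and $2^dL$ exits. For each edge $u\to w$, each lane of $u$ and each lane of $w$, add an arc from an exit of the first lane to an entrance of the second. Use each entrance and exit once. Every vertex then has at most three neighbours.

Each node has $B_0=O(k^4)$ vertices. Place those of $u$ at distinct lattice points of $B_0u+[0,B_0)^d$, with the centre of the first lane of node $0$ at the origin. Let $K=B_0M$. Every neighbour of a vertex $v$ is within $2B_0$ of one of the affine images $v$, $2v-Kb$ or $(v+Kb)/2$, with $b\in\{0,1\}^d$. For each of these affine maps $\alpha$ and each $r\le3$, let $\sigma(v)$ be the $r$th neighbour of $v$ if it exists and is within $2B_0$ of $\alpha(v)$. Otherwise let $\sigma(v)=\lfloor\alpha(v)\rfloor$. These $O(1)$ maps are $O(B_0)$-Lipschitz.

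\emph{The reduction.}
Let $(x,y)$ be an instance of unique disjointness. Put $\tau_0=0$, and publicly choose independent uniform nodes $\tau_1,\dots,\tau_{2N}$. Use one of two arrangements, each with probability $1/2$.
\begin{itemize}
\item[(A)] Take the \emph{hops} $\tau_0\to\tau_1\to\dots\to\tau_{2N}$. Assign the indices in $[N]$ to the hops $\tau_a\to\tau_{a+1}$, $a\in[N]$, by a random cyclic shift. The \emph{target} is $\tau_{2N}$.
\item[(B)] Choose $a\in[N]$ uniformly. Take the path $\tau_0\to\dots\to\tau_a$ and the cycle $\tau_{a+1}\to\dots\to\tau_{2N}\to\tau_{a+1}$. Assign the indices to $N$ hops of the cycle. The target is $\tau_a$.
\end{itemize}
Route each hop along the walk of length $k$ that shifts in the binary digits of its endpoint. Give $\tau_0$ the first lane of node $0$. Give every other $\tau_i$, and every intermediate visit to a node, a lane of its own, using a uniformly random injection into lanes $2,\dots,L$ at each node. The hops become arc-disjoint paths between centres of lanes.

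There are enough lanes with probability $1-o(1)$. To see this, set aside the first hop, and split the others into three classes in which no two hops share an index of $\tau$. For each class and each $r\in[k]$, the nodes reached after $r$ steps are independent and uniform, and there are at most $2N$ of them. A given node occurs at least $k$ times among them with probability at most $2^k/k!$. By a union bound, with probability $1-o(1)$ no node needs more than $3k^2+k$ lanes. If lanes run out, the players answer arbitrarily.

Send one unit along every hop, except that the hop with index $i$ carries $1-x_iy_i$. The flow on an arc is the inner product of $(1,0,\chi,x_i)$ and $(0,1,1,y_i)$ over $\mathbb F_2$. Here $\chi$ is the public bit saying whether the arc lies on a hop, and the last coordinates are zero if the arc has no index. For each arc, the players choose a public random matrix $G\in\mathrm{GL}_4(\mathbb F_2)$ and multiply their vectors by $G$ and $G^{-\top}$. The result is uniform among pairs of nonzero vectors with the given inner product. So the distribution of the shares depends only on the flow. The players run the protocol for shared flows, and accept if it returns the centre of the target's lane.

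\emph{Analysis.}
If $x$ and $y$ are disjoint, that centre is the only unbalanced vertex. The players then accept with probability at least $2/3-o(1)$.

Otherwise exactly one hop is missing. In both arrangements, after cyclically renaming the nodes of the cycle in (B), what remains is
\[
\tau_0\to\dots\to\tau_a\qquad\text{and}\qquad\tau_{a+1}\to\dots\to\tau_{2N},
\]
with $a$ uniform in $[N]$, independent uniform nodes, and uniformly assigned lanes. The two distributions agree up to $o(1)$ in total variation. Arrangement (A) accepts at the end of the second path, and (B) at the end of the first. These are different vertices, so the players accept with probability at most $1/2+o(1)$. A constant number of repetitions therefore decides unique disjointness.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In Lemmas~\ref{lem:det} and~\ref{lem:comm}, the parameter $D$ is an absolute constant. Hence so is the size of the circuits in Theorem~\ref{thm:flow}, and so are $n_0$ and $c$ in Theorem~\ref{thm:sim}. Take the largest $n_0$ and the smallest $c$ over the three parts, and fix $n\ge n_0$. Composing the two theorems, every flow gives a cake-cutting instance whose $(\eps,c)$-solutions reveal an unbalanced vertex, provided that
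\begin{equation}\label{eq:eps}
\eps\le\frac{1}{C_nKB^C}
\end{equation}
for a constant $C_n$ that depends on $n$.

A value query to the monotone instance is answered by one value $w=p_g(a,b)$ at a known point. Suppose that $g$ depends on the flow. By \eqref{eq:pg} and \eqref{eq:table}, the number $\alpha'w$ is within $D$ of the known number $\alpha'(b-2a)/2$. So $w$ is determined by $O(1)$ table entries at known locations. A value query can therefore be simulated by $O(1)$ probes or, for a shared flow, by $O(1)$ bits of communication.

For (a), use Lemma~\ref{lem:det}. Here $B=O(1)$, so \eqref{eq:eps} allows $K=\Theta(1/\eps)$, and $\Omega(\eps^{-2})$ queries are needed.

For (b) and (c), use Lemma~\ref{lem:comm} with $d=2$ and $d=1$, respectively. The largest $k$ allowed by \eqref{eq:eps} satisfies $2^k\ge\eps^{-1}/\polylog(1/\eps)$. Each valuation depends on at most one table, so Alice or Bob can play the role of each agent. This gives the communication bound $\eps^{-d}/\polylog(1/\eps)$, and the query bound in (b) follows. For $d=1$ the circuit is unary, so the valuations can be taken additive.

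It remains to simulate Robertson--Webb queries in the additive instance. By Theorem~\ref{thm:sim} and \eqref{eq:table}, the cake has a public partition into $\poly(1/\eps)$ intervals such that, on each of them, the function $x\mapsto v_i([0,x])$ is determined by $O(1)$ fixed table entries. An evaluation thus costs $O(1)$ bits. For a cut query, the player who knows $v_i$ also names the interval containing the answer and sends its entries. This costs $O(\log(1/\eps))$ bits and lets both players compute the exact answer. The query bound in (c) follows. Normalizing each agent's value for the whole cake to $1$ changes $\eps$ only by a constant factor.
\end{proof}

\end{document}
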